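\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks,linkcolor=black,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S}
\newcommand{\LL}{\mathcal L}
\newcommand{\HH}{\mathcal H}
\newcommand{\EE}{\mathcal E}
\newcommand{\DD}{\mathcal D}
\newcommand{\RR}{\mathcal R}
\newcommand{\TT}{\mathcal T}
\newcommand{\KK}{\mathcal K}
\newcommand{\BB}{\mathcal B}
\newcommand{\La}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\ep}{\epsilon}
\newcommand{\pa}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Flat vortex membranes]{Asymptotic stability of flat vortex membranes for the Gross--Pitaevskii equation in $d\geq4$ dimensions}
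\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The skew mean curvature flow is the formal law of motion for a $d$ dimensional quantized vortex in a superfluid filling $\R^{d+2}$. The superfluid itself is governed by the Gross--Pitaevskii equation.

We prove that for $d\geq4$ the flat vortex is asymptotically stable for the full Gross--Pitaevskii equation. Small localized perturbations, with no symmetry, exist globally, converge uniformly to the vortex and scatter, and their zero sets become flat. This is a case of a general theorem for Hamiltonian Schr\"odinger systems: every bounded local minimizer of the energy which is invariant under four independent translations is asymptotically stable, and so is every bounded stable solution invariant under five. Nothing is assumed about eigenvalues, resonances or limits at infinity.
\end{abstract}

\maketitle

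\section{Introduction}

The Gross--Pitaevskii equation
\begin{equation}\label{GP}
i\pa_tu+\Delta u+(1-|u|^2)u=0,\qquad u:\R\times\R^{d+2}\to\C,
\end{equation}
describes a superfluid of density $|u|^2$. Its vortices are the zero sets of $u$, which have codimension two. The basic example is the Ginzburg--Landau vortex
\[
V(y)=\rho(|y|)\frac{y_1+iy_2}{|y|},\qquad y\in\R^2.
\]
This is a smooth stationary solution in the plane, with $\rho$ increasing, $\rho(0)=0$, $\rho'(0)>0$ and $\rho(\infty)=1$. As a function of $(x,y)\in\R^d\times\R^2$, it solves \eqref{GP} and vanishes on the plane $\R^d\times\{0\}$. We call it the \emph{flat vortex membrane}.

A curved membrane whose core is thin is expected to follow the skew mean curvature flow (SMCF): its normal velocity is its mean curvature vector, rotated by a right angle. For this reduction see Lin \cite{Lin} and Jerrard \cite{J}. For $d=1$, solutions of \eqref{GP} that follow a given smooth closed embedded flow on a finite time interval were recently constructed by del Pino--Juneman--Musso--Wei \cite{dPJMW}.

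For the reduced model, the long time behaviour near a plane has been studied extensively. Li \cite{Li} proved global stability for smooth data. Building on the local theory in \cite{HT}, Huang--Li--Tataru \cite{HLT} obtained global regularity and scattering in low regularity Sobolev spaces for $d\geq4$, with the second fundamental form controlled in $L^2_tL^\infty_x$. Since then, Ifrim--Tataru \cite{IT} have treated cubic quasilinear Schr\"odinger flows in dimensions $d\geq2$. Lai--Shao--Zhang--Zhou \cite{LSZZ} and Shao--Zhang--Zhou \cite{SZZ} have reached the critical Besov space for SMCF when $d\geq5$ and $d\geq3$, respectively.

These results concern the reduced model only, and leave open whether the flat vortex itself is stable. For \eqref{GP}, scattering near the vortex free state $u=1$ was proved by Gustafson--Nakanishi--Tsai \cite{GNT1,GNT2}; see also Guo--Hani--Nakanishi \cite{GHN}. In the plane, $V$ minimizes the energy, by Mironescu \cite{Mi}, and it is orbitally stable, by Gravejat--Pacherie--Smets \cite{GPS}. The planar linearized flow is studied by Collot--Germain--Pacherie \cite{CGP} and L\"uhrmann--Schlag--Shahshahani \cite{LSS}, and the vortex of the relativistic abelian Higgs model in \cite{LPPSS}. We know of no earlier asymptotic stability theorem for a vortex line or membrane of \eqref{GP}.

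The passage from SMCF to \eqref{GP} brings several new difficulties. The nonlinearity is quadratic instead of cubic. The linearized flow is not unitary on $L^2$, its coefficients do not decay along the membrane, and it has no spectral gap. It carries sound waves, and possibly other waves bound to the core, in addition to the bending waves described by SMCF. Finally, \eqref{GP} is energy supercritical for $d\geq3$, so that global existence is itself in question.

\subsection{The main results}
The linearization of \eqref{GP} at $V$ is $i\pa_t\phi=L\phi$, where
\[
L\phi=-\Delta\phi-(1-|V|^2)\phi+2\operatorname{Re}(\overline V\phi)V.
\]
We denote its flow by $U(t)$. It extends to a group of isometries of the energy space $\HH$, the completion of $H^1$ in the norm $\la L\phi,\phi\ra^{1/2}$. Here and below $\la\cdot,\cdot\ra$ is the real $L^2$ product. With $n$ denoting the total space dimension, we set $s=2n+12$ and
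\begin{equation}\label{data}
\|\phi_0\|_{Y}=\sum_{|\kappa|\leq s}\|(1+|x|)^s\pa^\kappa\phi_0\|_{L^2(\R^n)}.
\end{equation}

\begin{thm}[Asymptotic stability of the flat vortex]\label{t:vortex}
Let $d\geq4$ and $n=d+2$. There is $\ep_0>0$ with the following property. For every Schwartz function $\phi_0$ with $\|\phi_0\|_Y\leq\ep_0$, equation \eqref{GP} has a unique global solution $u=V+\phi$ with $\phi\in C(\R;H^\infty)$ and $\phi(0)=\phi_0$. It satisfies
\begin{equation}\label{decay}
\|\phi\|_{L^\infty_tW^{2,\infty}}+\|\phi\|_{L^2_tW^{2,\infty}}\lesssim\|\phi_0\|_Y,
\qquad \lim_{t\to\pm\infty}\|\phi(t)\|_{W^{2,\infty}}=0,
\end{equation}
and there are $\phi_\pm\in\HH$ such that
\begin{equation}\label{scatter}
\lim_{t\to\pm\infty}\|\phi(t)-U(t)\phi_\pm\|_{\HH}=0.
\end{equation}
At each time the zero set of $u$ is a smooth graph $\{y=\zeta(t,x)\}$ over $\R^d$, with $\|\zeta(t)\|_{W^{2,\infty}}\lesssim\|\phi(t)\|_{W^{2,\infty}}$. In particular its second fundamental form belongs to $L^2_tL^\infty_x$ and tends to zero uniformly.
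\end{thm}

Apart from the statement about the zero set, the proof uses only the fact that $V$ is a bounded minimizer. It therefore applies to all systems of the form
\begin{equation}\label{NLS}
i\pa_tu+\Delta u=\nabla W(u),\qquad u:\R\times\R^d_x\times\R^m_y\to\C^N,
\end{equation}
where $m\geq1$ and $W$ is any smooth real function on $\C^N=\R^{2N}$. Equation \eqref{GP} corresponds to $W=\frac14(1-|u|^2)^2$. Let $Q=Q(y)$ be a bounded solution of $\Delta_yQ=\nabla W(Q)$ on $\R^m$, and put
\begin{gather*}
L_0=-\Delta_y+W''(Q),\qquad L=-\Delta_x+L_0,\\
\EE(w)=\int_{\R^m}\Big(\tfrac12|\nabla w|^2+W(Q+w)-W(Q)-\nabla W(Q)\cdot w\Big)dy.
\end{gather*}
For $w\in C_c^\infty$, $\EE(w)$ is the change in energy when $Q$ is replaced by $Q+w$.

\begin{defn}
We say that $Q$ is \emph{stable} if $L_0\geq0$. We say that $Q$ is a \emph{local minimizer} if, for some integer $M\geq m$ and some $\delta>0$, we have $\EE(w)\geq0$ for all $w\in C_c^\infty(\R^m)$ with $\|w\|_{H^M}<\delta$.
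\end{defn}

Local minimizers are stable. We define $U(t)$, $\HH$ and $Y$ as before, now with $n=d+m$.

\begin{thm}[Variational stability implies asymptotic stability]\label{t:general}
Let $Q(y)$ be a bounded stationary solution of \eqref{NLS}. Assume that either
\begin{enumerate}[label=(\alph*)]
\item $d\geq4$ and $Q$ is a local minimizer, or
\item $d\geq5$ and $Q$ is stable.
\end{enumerate}
Then there is $\ep_0>0$ such that, for every Schwartz function $\phi_0$ with $\|\phi_0\|_Y\leq\ep_0$, equation \eqref{NLS} has a unique global solution $u=Q+\phi$ with $\phi\in C(\R;H^\infty)$ and $\phi(0)=\phi_0$. This solution satisfies \eqref{decay} and \eqref{scatter}.
\end{thm}

\begin{rem}
The operator $L_0$ may have a kernel, resonances and continuous spectrum down to zero. The linearized flow on $\R^m$ may have internal modes and embedded eigenvalues, and $Q$ need not have any limit at infinity. Thus the theorem covers, for instance, every energy minimizing domain wall or multiple junction of a multi-component condensate. The weight in \eqref{data} is used only to provide angular regularity and a low frequency bound; see Theorem~\ref{t:precise}.
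\end{rem}

\begin{rem}
Our method does not reach $d\leq3$, and in particular says nothing about the nonlinear stability of vortex lines in $\R^3$. Also, the displacement of the membrane is small compared with its core. Hence Theorem~\ref{t:vortex} is not a statement about the thin core limit, and it neither contains nor follows from the results on SMCF.

The two thresholds in Theorem~\ref{t:general} can be understood from the example $W=\frac12(\operatorname{Re}u)^2-\frac13(\operatorname{Im}u)^3$. Here $Q=0$ is stable but is not a local minimizer, and $b=\operatorname{Im}u$ solves $(1-\Delta)^{-1}\pa_t^2b-\Delta b=b^2$. At low frequency this is the quadratic wave equation, which has small blow-up solutions in four space dimensions \cite{YZ}. We do not prove that the thresholds are optimal.
\end{rem}

The proof rests on two estimates. To state them, we introduce the operators
\[
\La=\Big(\frac{L}{1+L}\Big)^{1/4},\qquad \La_0=\Big(\frac{L_0}{1+L_0}\Big)^{1/4},
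\]
and, writing $x=r\theta$, the norms
\[
\|\psi\|_{\LL^\sigma}=\|\psi(r\theta,y)\|_{L^\sigma(r^{d-1}dr;\,L^2(\Sp^{d-1}\times\R^m))}.
\]
Throughout, $q=\frac{2d}{d-2}$ and $q'=\frac{2d}{d+2}$. The first estimate is linear.

\begin{prop}[Strichartz estimates]\label{p:linear}
Let $d\geq3$, let $Q$ be stable and let $l\geq0$ be an even integer. Suppose that $\phi\in C^1([0,T];H^\infty)$ solves $i\pa_t\phi=L\phi+f$, and that $f=f_1+\La g$. Then, uniformly in $T$,
\begin{equation}\label{linear}
\begin{aligned}
\|\La\phi\|_{L^\infty_TH^l}+\sum_{|\kappa|\leq l}\|\pa^\kappa\phi\|_{L^2_T\LL^q}
\lesssim{}&\|\phi(0)\|_{H^l}+\||D_x|^{-1/2}\phi(0)\|_{L^2}\\
&+\|f\|_{L^1_TH^l}+\|f_1\|_{L^2_T\LL^{q'}}+\|g\|_{L^1_TL^2}.
\end{aligned}
\end{equation}
\end{prop}

The second concerns the cubic part of the energy, that is, the symmetric form
\[
\BB(a,b,c)=\int_{\R^m}W'''(Q)(a,b,c)\,dy.
\]
It says that minimality is a null condition: one of the three factors always carries the operator $\La_0$, which is small on the nearly neutral modes.

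\begin{prop}[Null condition]\label{p:null}
If $Q$ is a local minimizer then, with $\|\cdot\|$ denoting the norm of $L^2(\R^m)$,
\begin{equation}\label{null}
|\BB(a,b,c)|\lesssim\big(\|\La_0a\|\|b\|+\|a\|\|\La_0b\|\big)\|c\|+\|a\|\|b\|_{H^m}\|\La_0c\|.
\end{equation}
\end{prop}

\subsection{An outline of the proof}
The argument has five steps.

\medskip
\emph{1. The equation for the perturbation.} In Section~\ref{s:eq} we reduce to $d=4$ or $d=5$ and formulate a bootstrap proposition. There are no modulation parameters. Translations and phase rotations of $Q$ which vary in $x$ are treated as waves that disperse along the membrane.

\medskip
\emph{2. Resolvent estimates.} Let $J$ be the complex structure of $\C^N$. Since $L_0$ does not commute with $J$, the flow cannot be diagonalized by the spectral theorem for $L_0$. However, after a Fourier transform in time the equation involves $-\Delta_x+(L_0-i\tau J)$, and the operator in parentheses is self-adjoint for each real $\tau$. Diagonalizing it leaves scalar Helmholtz equations in $x$, to which the uniform estimate of Kato--Yajima \cite{KY} applies. Positivity of $L_0$ is needed to identify the resulting solution with the causal one. This is done in Section~\ref{s:res}.

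Self-adjoint pencils of this kind are classical in Krein signature theory \cite{KM}, and self-adjoint families also underlie the transverse instability criterion of Rousset--Tzvetkov \cite{RT}. For wave equations, where the spectral theorem applies directly, dispersion along the flat directions has been used to prove stability of product solutions; see for example \cite{C,ABWY}.

\medskip
\emph{3. Energy and Strichartz estimates.} In Sections~\ref{s:energy} and \ref{s:str} we prove Proposition~\ref{p:linear}. We adapt Kato's smoothing argument \cite{K} to a flow which conserves only the degenerate quantity $\la L\phi,\phi\ra$. The use of smoothing estimates together with rotation fields goes back to Keel--Smith--Sogge \cite{KSS}, and angular regularity was used for \eqref{GP} in \cite{GHN}.

\medskip
\emph{4. Nonlinear estimates.} The linear bounds suffice for $d=5$. For $d=4$ they fail to control the quadratic terms at low frequency. In Section~\ref{s:null} we prove Proposition~\ref{p:null} and use it to remove this loss.

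\medskip
\emph{5. The final bootstrap.} Global existence, decay and scattering are deduced in Section~\ref{s:final}.

\section{The equation for the perturbation}\label{s:eq}

We identify $\C^N$ with $\R^{2N}$ and write $J$ for multiplication by $i$, so that $J^*=-J$ and $J^2=-1$. From now on the letter $i$ is reserved for the complexification of $\R^{2N}$. By elliptic regularity, all derivatives of $Q$ are bounded.

\subsection{Reduction of the dimension}
Suppose that $k$ of the variables $x$, denoted by $x''$, are regarded as additional $y$ variables. Then $L_0$ becomes $-\Delta_{x''}+L_0$, so stability is preserved. Local minimality is also preserved. Indeed, the new energy of $w$ is at least $\int\EE(w(x'',\cdot))\,dx''$, and
\[
\sup_{x''}\|w(x'',\cdot)\|_{H^M(\R^m)}\lesssim\|w\|_{H^{M+k}(\R^{k+m})}.
\]
The operator $L$ is unchanged, and the norm \eqref{data} does not increase. It therefore suffices to prove Theorem~\ref{t:general} under the hypothesis
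\begin{equation}\label{H}
d=4\text{ and $Q$ is a local minimizer},\qquad\text{or}\qquad d=5\text{ and $Q$ is stable}.
\end{equation}
The map $u\mapsto\overline{u(-t)}$ replaces $(W,Q)$ by $(W(\overline{\,\cdot\,}),\overline Q)$ and preserves \eqref{H}. We may thus restrict to $t\geq0$.

\subsection{Vector fields and local solutions}
The perturbation $\phi=u-Q$ solves
\begin{equation}\label{eq}
J\pa_t\phi=L\phi+F(\phi),\qquad F(\phi)=\nabla W(Q+\phi)-\nabla W(Q)-W''(Q)\phi.
\end{equation}
We write $F(\phi)=\frac12B(\phi,\phi)+F_3(\phi)$, where $B(a,b)\cdot c=W'''(Q)(a,b,c)$. The operator $G=-JL$ is a bounded perturbation of $J\Delta$ on each $H^l$, $l\in\Z$, and generates the group $U(t)$ there. Duhamel's formula for $J\pa_t\phi=L\phi+f$ is
\begin{equation}\label{duhamel}
\phi(t)=U(t)\phi(0)-\int_0^tU(t-t')Jf(t')\,dt'.
\end{equation}

Let $\Om^\gamma$ denote any product of $|\gamma|$ of the rotation fields $x_j\pa_{x_k}-x_k\pa_{x_j}$. These commute with $L$, $L_0$ and $J$. We put
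\[
Z^I=\pa^\kappa\Om^\gamma,\qquad |I|=|\kappa|+2|\gamma|,
\]
where $\pa$ includes both $x$ and $y$ derivatives. A composition $Z^IZ^{I'}$ is a linear combination of operators $Z^{I''}$ with $|I''|\leq|I|+|I'|$. Set
\[
\|\phi\|_{X^k}=\sum_{|I|\leq k}\|Z^I\phi\|_{L^2},\qquad |\phi|_k=\sum_{|I|\leq k}|Z^I\phi|.
\]
In each term produced by the chain rule for $Z^IF(\phi)$ with $|I|\leq k$, at most one factor has order greater than $k/2$. The functions $F$ and $F_3$, and their $y$ derivatives, vanish to second and third order respectively at $\phi=0$. This gives the pointwise bounds
\begin{equation}\label{chain}
|F(\phi)|_k\lesssim|\phi|_k|\phi|_{k/2},\qquad |F_3(\phi)|_k\lesssim|\phi|_k|\phi|_{k/2}^2,
\end{equation}
with constants depending on an upper bound for $|\phi|_{k/2}$.

For even $k\geq s$, Sobolev embedding gives $\||\phi|_{k/2}\|_{L^\infty}\lesssim\|\phi\|_{X^{k-2}}$. Hence $F$ is locally Lipschitz on $X^k$, and $\|F(\phi)\|_{X^k}\leq C(\|\phi\|_{X^{k-2}})\|\phi\|_{X^k}$. Also, $U(t)$ is a strongly continuous group on $X^k$. Picard iteration and Gronwall's inequality now yield the following.

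\begin{lemma}[Local solutions]\label{l:local}
For Schwartz data, \eqref{eq} has a unique maximal solution $\phi\in C([0,T^*);H^s)$. It belongs to $C^1([0,T^*);X^k)$ for every $k$. If $T^*<\infty$, then $\|\phi(t)\|_{X^s}$ is unbounded on $[0,T^*)$.
\end{lemma}

\subsection{The main result in terms of vector fields}
We measure the data and the solution by
\begin{align*}
\|\phi_0\|_{X}&=\|\phi_0\|_{X^s}+\sum_{2|\gamma|\leq s}\||D_x|^{-1/2}\Om^\gamma\phi_0\|_{L^2},\\
\|\phi\|_{S[0,T]}&=\sum_{2|\gamma|\leq s}\|\La\Om^\gamma\phi\|_{L^\infty_TH^{s-2|\gamma|}}+\sum_{|I|\leq s}\|Z^I\phi\|_{L^2_T\LL^q}.
\end{align*}
Hardy's inequality $\||D_x|^{-1/2}\psi\|_{L^2}\lesssim\||x|^{1/2}\psi\|_{L^2}$ gives $\|\phi_0\|_X\lesssim\|\phi_0\|_Y$. Thus Theorem~\ref{t:general} follows from the next statement.

\begin{thm}\label{t:precise}
Assume \eqref{H}. If $\phi_0$ is a Schwartz function and $\|\phi_0\|_X$ is sufficiently small, then $T^*=\infty$ and $\|\phi\|_{S[0,\infty)}\lesssim\|\phi_0\|_X$. Moreover, \eqref{decay} and \eqref{scatter} hold for $t\geq0$, with $\|\phi_0\|_X$ in place of $\|\phi_0\|_Y$.
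\end{thm}

Its proof is a continuity argument based on the following bound.

\begin{prop}[Bootstrap proposition]\label{p:boot}
Assume \eqref{H}. Let $T<T^*$ and suppose that $\eta:=\|\phi\|_{S[0,T]}\leq1$. Then, uniformly in $T$,
\begin{equation}\label{boot}
\|F(\phi)\|_{L^1_TX^s}\lesssim\eta^2,\qquad \eta\lesssim\|\phi_0\|_X+\eta^2.
\end{equation}
\end{prop}

\section{Function spaces and notations}\label{s:spaces}

In Sections \ref{s:spaces}--\ref{s:str} we assume only that $d\geq3$ and $L_0\geq0$, unless otherwise stated. The symbol $\|\cdot\|$ denotes an $L^2$ norm. Since $W''(Q)$ has bounded derivatives,
\[
\|\psi\|_{H^l}\approx\|(1+L)^{l/2}\psi\|,\qquad l\in\Z,
\]
and the same holds for $L_0$ on $\R^m$. The nonnegative operators $-\Delta_x$ and $L_0$ commute, and their sum is $L$. In particular $L$ is injective, and the joint functional calculus gives
\begin{gather}
\La_0=\La K\quad\text{for some $K$ with }\|K\|_{L^2\to L^2}\leq1,\qquad \|\La_0\psi\|\leq\|\La\psi\|,\label{La0}\\
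\|\La^{-1}\psi\|\lesssim\|\psi\|+\||D_x|^{-1/2}\psi\|,\qquad
\||D_x|^{1/2}\psi\|_{H^l}\lesssim\|\La\psi\|_{H^{l+1}}.\label{La1}
\end{gather}
Put $p=\frac{2d}{d-1}$. The embedding $\dot H^{1/2}(\R^d)\subset L^p$, which also holds for Hilbert space valued functions, and H\"older's inequality on the sphere show that
\begin{equation}\label{Lp}
\|\pa^\kappa\psi\|_{\LL^p}\lesssim\|\La\psi\|_{H^{|\kappa|+1}}.
\end{equation}

Next we introduce the smoothing operator
\[
\Gamma=|x|^{\beta-1}|D_x|^\beta,\qquad \beta=\tfrac1d.
\]
By Hardy's inequality, $\Gamma:H^1\to L^2$ is bounded, and hence so is $\Gamma^*:L^2\to H^{-1}$. The following lemma is a case of the Stein--Weiss inequality with angular integrability \cite{DL}. We include the short proof.

\begin{lemma}\label{l:SW}
For $\psi\in H^1$ we have $\|\psi\|_{\LL^q}\lesssim\|\Gamma\psi\|$. Every $f\in\LL^{q'}$ can be written as $f=\Gamma^*h$, where $h$ depends linearly on $f$ and $\|h\|\lesssim\|f\|_{\LL^{q'}}$.
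\end{lemma}

\begin{proof}
It suffices to show that $\mathcal S=|D_x|^{-\beta}|x|^{1-\beta}$ maps $L^2$ to $\LL^q$. Indeed, $\psi=\mathcal S\Gamma\psi$, and we can then take $h=\mathcal S^*f$.

Write $\tilde w(r)=\|w(r\cdot,\cdot)\|_{L^2(\Sp^{d-1}\times\R^m)}$. The kernel of $|D_x|^{-\beta}$ is $c|x|^{\beta-d}$, and
\[
\int_{\Sp^{d-1}}|r\theta-r'\omega|^{\beta-d}\,d\omega\lesssim|r-r'|^{\beta-1}(r+r')^{1-d}.
\]
Schur's test on the sphere therefore gives
\[
\widetilde{\mathcal Sw}(r)\lesssim\int_0^\infty|r-r'|^{\beta-1}(r+r')^{1-d}(r')^{d-\beta}\tilde w(r')\,dr'.
\]
In the variable $v=\log r$, this bounds $r^{d/q}\widetilde{\mathcal Sw}$ by the convolution of $r^{d/2}\tilde w$ with
\[
e^{(d/2-1)v}|e^v-1|^{\beta-1}(e^v+1)^{1-d}\lesssim|v|^{\beta-1}.
\]
Since $\frac12-\frac1q=\beta$, the Hardy--Littlewood--Sobolev inequality on $\R$ concludes the proof.
\end{proof}

We also need the elliptic estimate
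\begin{equation}\label{ell}
\|\Gamma\pa^\kappa\psi\|\lesssim\|\Gamma(1-\Delta)\psi\|,\qquad|\kappa|\leq2.
\end{equation}
To see this, take the Fourier transform in $y$. Then $\pa^\kappa(1-\Delta)^{-1}$ is a Mikhlin multiplier in $x$, uniformly in the $y$ frequency. Such multipliers are bounded on $L^2(|x|^{2\beta-2}dx)$, because this weight is in the class $A_2$; see \cite[Chapter V]{St}.

For the factors of low order in the nonlinear estimates, we set
\[
\psi^*(r)=\sup_{\theta\in\Sp^{d-1}}\|\psi(r\theta,\cdot)\|_{H^m(\R^m)},
\]
so that $|\psi(r\theta,y)|\lesssim\psi^*(r)$. We abbreviate $L^\sigma_r=L^\sigma(r^{d-1}dr)$.

\begin{lemma}\label{l:sob}
If $d\in\{4,5\}$, $2\leq\sigma<\infty$ and $\sigma\leq\tilde\sigma\leq\infty$, then
\[
\|\psi^*\|_{L^{\tilde\sigma}_r}\lesssim\sum_{|I|\leq m+9}\|Z^I\psi\|_{\LL^\sigma}.
\]
\end{lemma}

\begin{proof}
The case $\tilde\sigma=\sigma$ follows from $H^3(\Sp^{d-1})\subset L^\infty$, and uses only $|I|\leq m+6$. Applying it to $\pa_x^\kappa\psi$ with $|\kappa|\leq3$, we bound these functions in $L^\sigma_xH^m_y$. The embedding $H^3\subset L^\infty$ on unit balls of $\R^d$ then gives the case $\tilde\sigma=\infty$. The other cases follow by H\"older's inequality.
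\end{proof}

\section{Resolvent estimates}\label{s:res}

We use the following uniform bound for the free resolvent.

\begin{thm}[Kato--Yajima \cite{KY}; see also {\cite[Theorem 1.3]{MY}}]\label{t:KY}
Let $d\geq3$ and $0\leq\beta<\frac12$. Then
\[
\sup_{z\in\C\setminus\R}\big\||x|^{\beta-1}|D_x|^\beta(-\Delta_x-z)^{-1}|D_x|^\beta|x|^{\beta-1}\big\|_{L^2(\R^d)\to L^2(\R^d)}<\infty.
\]
\end{thm}

Let $\DD=C_c^\infty(\R\times(\R^d\setminus\{0\})\times\R^m;\R^{2N})$. This class is dense in $L^2(\R\times\R^n)$, and $\Gamma^*h\in C_c^\infty(\R;H^\infty)$ for $h\in\DD$. The causal solution of $J\pa_t\phi=L\phi+f$ is
\[
\RR f(t)=-\int_{-\infty}^tU(t-t')Jf(t')\,dt'.
\]

\begin{prop}\label{p:res}
For $h\in\DD$ we have $\|\Gamma\RR\Gamma^*h\|_{L^2(\R\times\R^n)}\leq C_d\|h\|_{L^2(\R\times\R^n)}$.
\end{prop}

\begin{proof}
\emph{Step 1: A damped equation.} Put $f=\Gamma^*h$. For $0<\alpha\leq1$, let $\phi_\alpha$ be the solution of
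\begin{equation}\label{damped}
(J-\alpha)\pa_t\phi_\alpha=(L+\alpha)\phi_\alpha+f
\end{equation}
which vanishes for large negative $t$. Since $(J-\alpha)^{-1}=-(J+\alpha)/(1+\alpha^2)$, the generator of \eqref{damped} is a bounded perturbation of $(J+\alpha)\Delta/(1+\alpha^2)$. The latter generates a contraction semigroup on each $H^l$, which converges strongly to $e^{tJ\Delta}$ as $\alpha\to0$. Hence $\phi_\alpha$ is smooth in time with values in $H^\infty$. By Duhamel's formula and Gronwall's inequality, $\phi_\alpha\to\RR f$ in $H^1$, uniformly on compact time intervals.

Let $e(t)=\la(L+\alpha)\phi_\alpha,\phi_\alpha\ra$. Since $L\geq0$, this is comparable to $\|\phi_\alpha\|_{H^1}^2$ for fixed $\alpha$. For times beyond the support of $f$,
\[
e'=-2\alpha\|\pa_t\phi_\alpha\|^2=-\frac{2\alpha}{1+\alpha^2}\|(L+\alpha)\phi_\alpha\|^2\leq-\alpha^2e.
\]
The same argument applies to $\pa_t\phi_\alpha$. Thus $\pa_t\phi_\alpha$ decays exponentially in $H^1$ and, by \eqref{damped}, $\phi_\alpha$ decays exponentially in $H^2$.

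\emph{Step 2: Diagonalization at a fixed time frequency.} We may now take the Fourier transform of \eqref{damped} in time. This gives
\[
(-\Delta_x+\mathcal A_\tau+i\alpha\tau)\widehat{\phi_\alpha}(\tau)=-\Gamma^*\widehat h(\tau),\qquad \mathcal A_\tau=L_0+\alpha-i\tau J.
\]
The matrix $iJ$ is Hermitian, so $\mathcal A_\tau$ is self-adjoint on $L^2(\R^m;\C^{2N})$. Fix $\tau\neq0$. By the spectral theorem, there is a unitary map $\mathcal U$ onto a space $L^2(d\omega)$ which turns $\mathcal A_\tau$ into multiplication by a real function $\lambda(\omega)$. As $\mathcal U$ acts only in $y$, it commutes with $\Delta_x$, $\Gamma$ and $\Gamma^*$. For almost every $\omega$ we obtain the scalar identity
\[
\Gamma\,\mathcal U\widehat{\phi_\alpha}(\tau)(\cdot,\omega)=-\Gamma\big(-\Delta_x+\lambda(\omega)+i\alpha\tau\big)^{-1}\Gamma^*\,\mathcal U\widehat h(\tau)(\cdot,\omega).
\]
Applying Theorem~\ref{t:KY} and integrating in $\omega$, we find $\|\Gamma\widehat{\phi_\alpha}(\tau)\|\leq C_d\|\widehat h(\tau)\|$. By Plancherel's theorem, $\|\Gamma\phi_\alpha\|_{L^2(\R\times\R^n)}\leq C_d\|h\|_{L^2(\R\times\R^n)}$. It remains to let $\alpha\to0$ and use Fatou's lemma.
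\end{proof}

\section{Energy estimates}\label{s:energy}

The flow $U(t)$ conserves $\|L^{1/2}\psi\|$. Since $G^*=LJ$ and $J(LJ)=-GJ$, we also have
\begin{equation}\label{adjoint}
(U(t)J)^*=-U(-t)J.
\end{equation}
From these two facts we derive estimates at the level of $\|\La\psi\|$. Let
\[
\mu=(L(1+L))^{1/2},\qquad E_j=\mathbf 1_{[2^j,2^{j+1})}(\mu),\quad j\in\Z.
\]
The orthogonal projections $E_j$ sum to the identity, because $L$ is injective. From $\La=\mu^{-1/2}L^{1/2}=\mu^{1/2}(1+L)^{-1/2}$ we obtain
\begin{equation}\label{Ej}
\begin{gathered}
\|E_j\La\psi\|\lesssim2^{-j/2}\|L^{1/2}\psi\|,\qquad \|E_j\La\psi\|\lesssim2^{j/2}\|\psi\|_{H^{-1}},\\
\|\La E_j\psi\|_{H^1}\lesssim2^{j/2}\|\psi\|.
\end{gathered}
\end{equation}

\begin{lemma}\label{l:bounded}
The operators $\La U(t)J\La$ are bounded on $L^2$, uniformly in $t\in\R$.
\end{lemma}

\begin{proof}
By \eqref{Ej} and conservation of energy,
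\[
\|E_j\La U(t)J\La E_k\psi\|\lesssim2^{-j/2}\|L^{1/2}J\La E_k\psi\|\lesssim2^{-j/2}\|\La E_k\psi\|_{H^1}\lesssim2^{(k-j)/2}\|\psi\|.
\]
Taking adjoints with \eqref{adjoint} gives the same bound with $j$ and $k$ exchanged. Thus $\|E_j\La U(t)J\La E_k\|\lesssim2^{-|j-k|/2}$, and Schur's test applies.
\end{proof}

For $h\in L^2(\R\times\R^n)$ with compact support in time, define
\[
\TT h=\int_\R U(-t)J\Gamma^*h(t)\,dt\in H^{-1}.
\]

\begin{lemma}\label{l:T}
We have $\|\La\TT h\|\lesssim\|h\|_{L^2(\R\times\R^n)}$. Dually, for $g\in H^\infty$,
\begin{equation}\label{smooth}
\|\Gamma U(t)J\La g\|_{L^2(\R\times\R^n)}\lesssim\|g\|.
\end{equation}
\end{lemma}

\begin{proof}
By density we may assume that $h\in\DD$.

\emph{Step 1: The energy identity.} Let $f=\Gamma^*h$ and $\phi=\RR f$. Then
\[
\frac{d}{dt}\la L\phi,\phi\ra=2\la J\pa_t\phi-f,\pa_t\phi\ra=-2\la h,\pa_t\Gamma\phi\ra,
\]
and $\phi(t)=-U(t)\TT h$ for large $t$. By Proposition~\ref{p:res}, $\KK=\Gamma\RR\Gamma^*$ extends to a bounded operator on $L^2(\R\times\R^n)$. It commutes with time translations, and hence with Fourier multipliers in $t$. Therefore
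\begin{equation}\label{half}
\|L^{1/2}\TT h\|^2=-2\int_\R\la h,\pa_t\KK h\ra\,dt\lesssim\||D_t|^{1/2}h\|^2_{L^2(\R\times\R^n)}.
\end{equation}

\emph{Step 2: Splitting the time frequency.} Fix $\chi\in C_c^\infty(\R)$ with integral one. Let $h_j$ be the convolution in time of $h$ with $2^j\chi(2^j\cdot)$. Since $h-h_j$ has zero time integral, we can write $h=h_j+\pa_tk_j$ with $h_j,k_j\in\DD$. Integration by parts gives $\TT\pa_tk_j=G\TT k_j$, and we have $\|G\psi\|_{H^{-1}}\lesssim\|L^{1/2}\psi\|$. By \eqref{Ej} and \eqref{half},
\begin{align*}
\|E_j\La\TT h\|^2&\lesssim2^{-j}\|L^{1/2}\TT h_j\|^2+2^j\|L^{1/2}\TT k_j\|^2\\
&\lesssim\int_\R\Big(\frac{|\tau|}{2^j}|\widehat\chi(2^{-j}\tau)|^2+\frac{2^j}{|\tau|}|1-\widehat\chi(2^{-j}\tau)|^2\Big)\|\widehat h(\tau)\|^2\,d\tau\\
&\lesssim\int_\R\min\Big(\frac{|\tau|}{2^j},\frac{2^j}{|\tau|}\Big)\|\widehat h(\tau)\|^2\,d\tau.
\end{align*}
Summing over $j\in\Z$ proves the first assertion. The second follows from the identity
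\[
\int_\R\la\Gamma U(t)J\La g,h(t)\ra\,dt=-\la g,\La\TT h\ra,
\]
which is a consequence of \eqref{adjoint}.
\end{proof}

\section{Strichartz estimates}\label{s:str}

\begin{proof}[Proof of Proposition~\ref{p:linear}]
\emph{Step 1: The undifferentiated bound.} We claim that if $\phi(0)=J\La g_0$ and $f=\Gamma^*h+\La g$, then
\begin{equation}\label{level0}
\|\La\phi\|_{L^\infty_TL^2}+\|\Gamma\phi\|_{L^2_TL^2}\lesssim\|g_0\|+\|h\|_{L^2_TL^2}+\|g\|_{L^1_TL^2}.
\end{equation}
Formula \eqref{duhamel} depends continuously on $(g_0,h,g)$ in these norms, with values in $C([0,T];H^{-1})$. By weak lower semicontinuity, we may therefore assume that $g_0$ and $g$ are smooth and that $h\in\DD$ is supported in $0<t<T$.

The contributions of $g_0$ and $g$ are bounded by Lemma~\ref{l:bounded}, estimate \eqref{smooth} and Minkowski's inequality. The contribution of $h$ is $\RR\Gamma^*h$. For it, the second norm in \eqref{level0} is bounded by Proposition~\ref{p:res}. The first is bounded by Lemma~\ref{l:T}, since
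\[
\RR\Gamma^*h(t)=-\TT\big(\mathbf 1_{(-\infty,0)}\,h(\cdot+t)\big).
\]
This proves the claim.

We apply it with $g_0=-\La^{-1}J\phi(0)$, using \eqref{La1}, and with $f_1=\Gamma^*h$ as in Lemma~\ref{l:SW}. Then the left side of \eqref{level0} is bounded by the right side of \eqref{linear}.

\emph{Step 2: Commuting with the generator.} For $1\leq j\leq l/2$, the function $G^j\phi$ solves the linear equation with data and source
\[
G^j\phi(0)=-JLG^{j-1}\phi(0),\qquad -JG^jJf=-LG^{j-1}Jf.
\]
Since $L=\La\cdot\La^3(1+L)$, these have the form $J\La\tilde g_0$ and $\La\tilde g$, where $\|\tilde g_0\|\lesssim\|\phi(0)\|_{H^l}$ and $\|\tilde g(t)\|\lesssim\|f(t)\|_{H^l}$. By \eqref{level0} and Step 1, the quantity
\begin{equation}\label{Gj}
\sum_{0\leq j\leq l/2}\Big(\|\La G^j\phi\|_{L^\infty_TL^2}+\|\Gamma G^j\phi\|_{L^2_TL^2}\Big)
\end{equation}
is bounded by the right side of \eqref{linear}.

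\emph{Step 3: Elliptic regularity.} Put $\|\psi\|_{\Gamma,k}=\sum_{|\kappa|\leq k}\|\Gamma\pa^\kappa\psi\|$. The operator $\Gamma$ commutes with matrix valued functions of $y$, and $-\Delta=JG-W''(Q)$. Hence \eqref{ell} gives
\[
\|\psi\|_{\Gamma,k+2}\lesssim\|G\psi\|_{\Gamma,k}+\|\psi\|_{\Gamma,k}.
\]
Next, the identity $1=\La^4+(1+L)^{-1}$ yields
\[
\|L\psi\|_{H^k}=\|G\psi\|_{H^k}\lesssim\|\La G\psi\|_{H^k}+\|L\psi\|_{H^{k-2}}\lesssim\|\La G\psi\|_{H^k}+\|\La\psi\|_{H^k}.
\]
Consequently
\[
\|\La\psi\|_{H^{k+2}}\lesssim\|L\psi\|_{H^k}+\|\La\psi\|_{H^k}\lesssim\|\La G\psi\|_{H^k}+\|\La\psi\|_{H^k}.
\]
By induction, \eqref{Gj} controls $\|\La\phi\|_{L^\infty_TH^l}$ and the $L^2_T$ norm of $\|\phi\|_{\Gamma,l}$. Lemma~\ref{l:SW} completes the proof.
\end{proof}

\section{The null condition and the nonlinear estimates}\label{s:null}

\subsection{The null condition}
In this subsection all norms are taken over $\R^m$.

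\begin{proof}[Proof of Proposition~\ref{p:null}]
Since $H^M\subset L^\infty$, the functional $\EE$ is continuous on $H^M$. It is therefore nonnegative on a ball around the origin. Let $w$ range over a bounded subset of $H^M$. Taylor's formula gives, for $0<\lambda\leq\lambda_0$ and both signs,
\[
0\leq\EE(\pm\lambda w)\leq\frac{\lambda^2}{2}\|L_0^{1/2}w\|^2\pm\frac{\lambda^3}{6}\BB(w,w,w)+C\lambda^4,
\]
where $\lambda_0$ and $C$ depend on the bounded set. Thus $|\BB(w,w,w)|\lesssim\lambda^{-1}\|L_0^{1/2}w\|^2+\lambda$. Choose $\lambda$ to be a small fixed multiple of $\|L_0^{1/2}w\|$, or let $\lambda\to0$ if this norm vanishes. We obtain
\begin{equation}\label{cubic}
|\BB(w,w,w)|\lesssim\|L_0^{1/2}w\|.
\end{equation}

Let $P=\mathbf 1_{[0,1]}(L_0)$ and $P^\perp=1-P$. Then
\[
\|Pc\|_{L^\infty}\lesssim\|Pc\|_{H^M}\lesssim\|c\|,\qquad \|L_0^{1/2}Pc\|+\|P^\perp c\|\lesssim\|\La_0c\|.
\]
For unit vectors $a,b,c\in L^2$, apply \eqref{cubic} to the eight functions $\pm Pa\pm Pb\pm Pc$. Polarization gives $|\BB(Pa,Pb,Pc)|\lesssim\|\La_0a\|+\|\La_0b\|+\|\La_0c\|$. By homogeneity, for all $a,b,c\in L^2$,
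\[
|\BB(Pa,Pb,Pc)|\lesssim\|\La_0a\|\|b\|\|c\|+\|a\|\|\La_0b\|\|c\|+\|a\|\|b\|\|\La_0c\|.
\]
The remaining part of $\BB(a,b,c)$ is
\[
\BB(P^\perp a,b,Pc)+\BB(Pa,P^\perp b,Pc)+\BB(a,b,P^\perp c).
\]
We place $Pc$ in $L^\infty$ in the first two terms, and $b\in H^m\subset L^\infty$ in the third. This proves \eqref{null}.
\end{proof}

We use the null condition in the following form.

\begin{lemma}\label{l:split}
Let $Q$ be a local minimizer, and let $a\in L^2$, $b\in H^m$ and $\nu>0$. Put
\[
A_0=\|\La_0a\|\|b\|+\|a\|\|\La_0b\|+\nu,\qquad A_1=\|a\|\|b\|_{H^m}.
\]
Then $B(a,b)=f+\La_0g$, where $\|f\|\lesssim A_0$ and $\|g\|\lesssim A_1$. The functions $f$ and $g$ depend continuously on $(a,b,\nu)$.
\end{lemma}

\begin{proof}
Set $w=(A_0^2+A_1^2\La_0^2)^{-1}B(a,b)$, $f=A_0^2w$ and $g=A_1^2\La_0w$. By \eqref{null},
\[
A_0^2\|w\|^2+A_1^2\|\La_0w\|^2=\BB(a,b,w)\lesssim A_0\|w\|+A_1\|\La_0w\|.
\]
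Hence $A_0\|w\|+A_1\|\La_0w\|\lesssim1$, which gives both bounds.
\end{proof}

\subsection{The nonlinear estimates}

\begin{proof}[Proof of Proposition~\ref{p:boot}]
Define
\begin{align*}
\mathsf a(t,r)&=\sum_{|I|\leq s}\|Z^I\phi(t,r\cdot,\cdot)\|_{L^2(\Sp^{d-1}\times\R^m)},\\
\mathsf b(t,r)&=\sum_{|I|\leq s/2}(Z^I\phi(t))^*(r).
\end{align*}
Since $s=2n+12$ and $d\geq4$, we have $\frac s2+m+9\leq s-1$. By the definition of $S[0,T]$, estimate \eqref{Lp} and Lemma~\ref{l:sob},
\begin{equation}\label{ab}
\begin{gathered}
\|\mathsf a\|_{L^2_TL^q_r}\lesssim\eta,\qquad
\|\mathsf b\|_{L^2_TL^\sigma_r}\lesssim\eta\quad(q\leq\sigma\leq\infty),\\
\|\mathsf b\|_{L^\infty_TL^\sigma_r}\lesssim\eta\quad(p\leq\sigma\leq\infty).
\end{gathered}
\end{equation}
In particular $|\phi|_{s/2}\lesssim\mathsf b\lesssim1$, so \eqref{chain} holds for $k=s$ with uniform constants.

\emph{Step 1: The $L^1_TX^s$ bound.} We have $\frac1q+\frac1d=\frac12$, and $d\geq q$ because $d\geq4$. Therefore
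\[
\|F(\phi)\|_{L^1_TX^s}\lesssim\|\mathsf a\mathsf b\|_{L^1_TL^2_r}\leq\|\mathsf a\|_{L^2_TL^q_r}\|\mathsf b\|_{L^2_TL^d_r}\lesssim\eta^2.
\]
This is the first bound in \eqref{boot}.

For the second, we apply Proposition~\ref{p:linear} to each $\Om^\gamma\phi$ with $2|\gamma|\leq s$, taking $l=s-2|\gamma|$. It remains to find a decomposition
\begin{equation}\label{goal}
\Om^\gamma F(\phi)=f_1+\La g,\qquad \|f_1\|_{L^2_T\LL^{q'}}+\|g\|_{L^1_TL^2}\lesssim\eta^2.
\end{equation}
We may assume that $\eta>0$.

\emph{Step 2: The case $d=5$.} Here $q=\frac{10}3$, $q'=\frac{10}7$ and $p=\frac52$, so $\frac1{q'}=\frac1q+\frac1p$. We take $g=0$ and estimate
\[
\|\Om^\gamma F(\phi)\|_{L^2_T\LL^{q'}}\lesssim\|\mathsf a\|_{L^2_TL^q_r}\|\mathsf b\|_{L^\infty_TL^p_r}\lesssim\eta^2.
\]

\emph{Step 3: The case $d=4$.} Here $q=4$, $q'=\frac43$ and $p=\frac83$. The terms of cubic and higher order satisfy
\[
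\|\Om^\gamma F_3(\phi)\|_{L^2_T\LL^{4/3}}\lesssim\|\mathsf a\|_{L^2_TL^4_r}\|\mathsf b\|^2_{L^\infty_TL^4_r}\lesssim\eta^3.
\]
The coefficients of $B$ depend only on $y$. Hence $\Om^\gamma B(\phi,\phi)$ is a sum of terms $B(\phi',\phi'')$, where $\phi'=\Om^{\gamma'}\phi$ and $\phi''=\Om^{\gamma''}\phi$, with $2|\gamma'|\leq s$ and $2|\gamma''|\leq s/2$. At each point $(t,x)$ we apply Lemma~\ref{l:split} with $\nu=\eta^2e^{-t-|x|^2}$. This gives $B(\phi',\phi'')=f+\La_0\tilde g$, where
\begin{equation}\label{fg}
\begin{aligned}
\|f\|_{L^2_y}&\lesssim\|\La_0\phi'\|_{L^2_y}\,\mathsf b+\|\phi'\|_{L^2_y}\,\mathsf c+\nu,\\
\|\tilde g\|_{L^2_y}&\lesssim\|\phi'\|_{L^2_y}\,\mathsf b,
\end{aligned}
\end{equation}
and $\mathsf c(t,r)=\sup_\theta\|\La_0\phi''(t,r\theta,\cdot)\|_{L^2_y}$. By \eqref{La0} and Sobolev embedding on $\Sp^3$,
\[
\|\La_0\phi'\|_{L^\infty_TL^2}+\|\mathsf c\|_{L^\infty_TL^2_r}\lesssim\sum_{2|\tilde\gamma|\leq s}\|\La\Om^{\tilde\gamma}\phi\|_{L^\infty_TL^2}\leq\eta.
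\]
We take the $L^2_\theta$ norm in \eqref{fg}, and then use H\"older's inequality and \eqref{ab}. The result is
\begin{align*}
\|f\|_{L^2_T\LL^{4/3}}&\lesssim\|\La_0\phi'\|_{L^\infty_TL^2}\|\mathsf b\|_{L^2_TL^4_r}+\|\mathsf a\|_{L^2_TL^4_r}\|\mathsf c\|_{L^\infty_TL^2_r}+\eta^2\lesssim\eta^2,\\
\|\tilde g\|_{L^1_TL^2}&\lesssim\|\mathsf a\|_{L^2_TL^4_r}\|\mathsf b\|_{L^2_TL^4_r}\lesssim\eta^2.
\end{align*}
Finally, $\La_0\tilde g=\La K\tilde g$ by \eqref{La0}. This proves \eqref{goal}, and with it the proposition.
\end{proof}

\section{Global solutions and scattering}\label{s:final}

\begin{proof}[Proof of Theorem~\ref{t:precise}]
Put $\ep=\|\phi_0\|_X$. By Lemmas \ref{l:local} and \ref{l:SW}, the function $T\mapsto\|\phi\|_{S[0,T]}$ is finite and continuous on $[0,T^*)$. Its value at $T=0$ is $O(\ep)$. If $\ep$ is small, Proposition~\ref{p:boot} and continuity give
\[
\|\phi\|_{S[0,T]}\lesssim\ep,\qquad\|F(\phi)\|_{L^1_TX^s}\lesssim\ep^2\qquad\text{for all }T<T^*.
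\]
The group $U(t)$ is bounded on $X^s$ for bounded $t$. By \eqref{duhamel}, the norm $\|\phi(t)\|_{X^s}$ cannot blow up in finite time. Thus $T^*=\infty$.

The case $\sigma=\infty$ of \eqref{ab} now gives
\[
\|\phi\|_{L^2(0,\infty;W^{4,\infty})}+\|\phi\|_{L^\infty(0,\infty;W^{4,\infty})}\lesssim\ep.
\]
By \eqref{eq}, $\pa_t\phi$ is bounded in $W^{2,\infty}$. Hence $t\mapsto\|\phi(t)\|_{W^{2,\infty}}$ is both Lipschitz and square integrable, and so it tends to zero. This proves \eqref{decay}.

Finally, $F(\phi)\in L^1(0,\infty;H^1)$, the space $H^1$ embeds in $\HH$, and $U(t)$ is isometric on $\HH$. Therefore
\[
\phi_+=\phi_0-\int_0^\infty U(-t)JF(\phi(t))\,dt
\]
is well defined in $\HH$, and
\[
\|\phi(t)-U(t)\phi_+\|_\HH\lesssim\|F(\phi)\|_{L^1(t,\infty;H^1)}\longrightarrow0.
\]
This proves \eqref{scatter}.
\end{proof}

By the reductions in Section~\ref{s:eq}, this also proves Theorem~\ref{t:general}.

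\begin{proof}[Proof of Theorem~\ref{t:vortex}]
For $W=\frac14(1-|u|^2)^2$ and $Q=V$, we have $\EE(w)\geq0$ for every $w\in C_c^\infty(\R^2;\C)$. This is Mironescu's theorem \cite{Mi}; see \cite[Proposition 2 and Section 2.2]{GPS} for the statement in this form. Thus $V$ is a local minimizer, and Theorem~\ref{t:general}(a) gives the global solution together with \eqref{decay} and \eqref{scatter}.

It remains to describe the zero set. The function $V$ vanishes only at $y=0$, where its differential is invertible. Also, $|V|$ is bounded below outside any neighbourhood of $0$. Since $\phi(t)$ is uniformly small in $C^1$, the map $y\mapsto u(t,x,y)$ has exactly one zero $\zeta(t,x)$. This zero is nondegenerate and satisfies $|\zeta|\lesssim\|\phi(t)\|_{L^\infty}$. By the implicit function theorem, $\zeta$ is smooth. Differentiating $V(\zeta)+\phi(t,x,\zeta)=0$ twice in $x$ gives $\|\zeta(t)\|_{W^{2,\infty}}\lesssim\|\phi(t)\|_{W^{2,\infty}}$. The second fundamental form of the graph is bounded by a constant times $|\nabla_x^2\zeta|$, so the last assertion follows from \eqref{decay}.
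\end{proof}

\end{document}
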